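# Contact defects are nonlinearly stable and move like zeros of the heat equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Oscillatory reaction–diffusion systems have four generic types of defects. Contact defects are the one type for which nonlinear stability has remained open. We prove that a spectrally stable, transverse contact defect is orbitally stable under all small bounded perturbations, with no assumption of localization or symmetry. A perturbation of size $|x|^{-a}$, $0\le a<2$, displaces the defect by $O(t^{(1-a)/2})$, and this rate is attained. We also derive the law of interaction: widely separated contact defects follow the zeros of one solution of the linear heat equation.

## 1. Introduction

### 1.1 Previous results

Sandstede and Scheel [SS1] classified generic defects into sinks, transmission defects, sources and contact defects. Spectral stability is known to imply nonlinear stability under localized perturbations for sinks [SS1], transmission defects [GSU] and sources [BNSZ1, BNSZ2].

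A contact defect travels at the group velocity of its background wave train, so perturbations are transported neither towards its core nor away from it. Its tails decay like $1/|x|$ and its phase diverges logarithmically. The known results concern existence and robustness [SS1], the Evans function [SS2], persistence on large intervals [IS] and snaking [RS].

Ivanov and Sandstede [IS] were motivated by the observation that such defects attract each other. They announce spectral results for truncated defects, and they single out nonlinear stability as difficult because of the logarithmic phase. To my knowledge, neither nonlinear stability nor a law of motion has been proved before.

For wave trains without defects, stability under bounded perturbations is due to de Rijk [dR], and large modulations are treated in [AdR]. Homogeneous oscillations are treated in [GS]. Degenerate viscous shocks [Ho] are a scalar analogue of contact defects.

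### 1.2 Hypotheses

We consider
$$\mathcal F(u):=u_t-Du_{xx}-F(u,u_x)=0,\qquad x\in\mathbb R,\quad u\in\mathbb R^N. \tag{1.1}$$
Here $D$ is a positive diagonal matrix, and $F$ is smooth with bounded derivatives of every order $\ge1$. Its partial derivatives are denoted by $F_1,F_2$. A reaction–diffusion system in a frame moving with speed $c$ is the case $F=cu_x+f(u)$. There the boundedness assumption is no restriction: our solutions stay near the range of the defect, so $f$ may be cut off.

We write $\langle x\rangle=1+|x|$. "Periodic" means 1-periodic in time, and $(\cdot,\cdot)$ is the inner product of $L^2(\mathbb R/\mathbb Z)$.

Let $u_0(t+kx)$ be a nonconstant periodic solution. The case $k=0$ is allowed, and is the case of [IS]. Put
$$\mathcal N_q(g)=g'-(k+q)^2Dg''-F(g,(k+q)g'),$$
so that $\mathcal N_0(u_0)=0$. Let $A_0$ be the linearization of $\mathcal N_0$ at $u_0$, and set
$$B=2kD\partial+F_2(u_0,ku_0'),\qquad A(\mu)=A_0-\mu B-\mu^2D .$$
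The function $e^{\lambda t+\mu x}g(t+kx)$ solves the linearization about the wave train if and only if $(\lambda+A(\mu))g=0$.

**(H1) Stable wave train with zero group velocity.** For $\operatorname{Re}\lambda\ge0$ and $\mu\in i\mathbb R$, the operator $\lambda+A(\mu)$ is injective unless $(\lambda,\mu)\in2\pi i\mathbb Z\cdot(1,k)$. Zero is an algebraically simple eigenvalue of $A_0$. The adjoint null vector $p$, normalized by $(p,u_0')=1$, satisfies $(p,Bu_0')=0$. Let $u_1$ solve $A_0u_1=Bu_0'$, and define $g_d,g_\nu$ by
$$g_d=Du_0'+Bu_1,\qquad \mathcal N_q(u_0+qu_1)=-q^2g_\nu+O(q^3).$$
We assume $d:=(p,g_d)>0$ and $\nu:=(p,g_\nu)\neq0$, and put $\kappa=\nu/d$.

Thus the critical spectral curve is $\lambda=d\mu^2+\dots$, and the wave train with wave number $k+q$ has frequency $1+\nu q^2+\dots$.

**(H2) Contact defect.** $U$ is a bounded periodic solution of (1.1). There is a smooth function $\theta(x)$ such that, with $q=\theta'$ and $\vartheta=t+kx+\theta(x)$,
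$$U=u_0(\vartheta)+q\,u_1(\vartheta)+\varrho ,$$
where, as $|x|\to\infty$,
$$|q|\asymp|x|^{-1},\qquad |q'+\kappa q^2|+|q''|+|\varrho_x-k\varrho_t|=O(|x|^{-3}),\qquad \partial^\alpha\varrho=O(x^{-2})\quad(|\alpha|\le2).$$

Let $\mathcal L=\partial_t-D\partial_x^2-F_2(U,U_x)\partial_x-F_1(U,U_x)$.

**(H3) Spectral stability and transversality.**

1. If $\operatorname{Re}\lambda\ge0$ and $\lambda\notin2\pi i\mathbb Z$, then $(\lambda+\mathcal L)v=0$ has no nonzero bounded periodic solution.
2. For some $\eta>0$, every periodic solution of $\mathcal Lv=0$ with $|v|\le Ce^{\eta|x|}$ lies in $\mathcal K=\operatorname{span}\{U_t,U_x\}$.

These hypotheses describe the generic contact defect of [SS1, SS2], assumed spectrally stable. On the spatial centre manifold one has $\theta'=q$ and $q'=-\kappa q^2+O(q^3)$ [DSSS]. So (H2) is the expansion of a defect that lies outside the strong stable and unstable manifolds. It corresponds to Hypothesis 1 of [IS], and (H3.2) to their transversality Hypothesis 4. We do not assume reversibility.

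Integrating $(1/q)'=\kappa+O(1/|x|)$ gives constants $\theta_\pm$ such that
$$q=\frac1{\kappa x}+O\Big(\frac{\log|x|}{x^2}\Big),\qquad \theta=\frac{\log|x|}\kappa+\theta_\pm+O\Big(\frac{\log|x|}{|x|}\Big)\qquad(x\to\pm\infty). \tag{1.2}$$
Let $\theta_*=\theta_+-\theta_-$ be the phase jump. For a periodic function $g$ we write
$$g[\xi,\psi](x,t)=g(x-\xi,\;t+k\xi+\psi).$$
For constants $\xi$ and $\psi$, the function $U[\xi,\psi]$ is the defect with position $\xi$ and phase $\psi$. We also use this notation when $\xi$ and $\psi$ are functions.

### 1.3 Results

We assume (H1)–(H3) throughout.

**Theorem A (nonlinear stability).** Let $0\le a<2$. There are $\varepsilon_0,C>0$ with the following property. If
$$\varepsilon:=\|\langle x\rangle^a(u(\cdot,0)-U(\cdot,0))\|_{L^\infty}\le\varepsilon_0,$$
then there are $\xi(t),\tau(t)$ such that for all $t\ge0$
$$\|(u-U[\xi(t),0])(\cdot,t)\|_{L^\infty}+|\tau(t)|\le C\varepsilon(1+t)^{-a/2},\qquad|\xi(t)|\le C\varepsilon(1+t)^{(1-a)/2}, \tag{1.3}$$
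$$|u-U[\xi(t),\tau(t)]|(x,t)\le C\varepsilon(1+t)^{-(1+a)/2}\langle x-\xi(t)\rangle . \tag{1.4}$$

For $a=0$ this is orbital stability in $L^\infty$, with local convergence to the family of defects. For $a>1$ the solution converges uniformly to $U$ itself, with no shift in position or phase.

Define
$$\Phi_a(X)=(4\pi d)^{-1/2}\int_0^\infty Y^{1-a}e^{-(X-Y)^2/4d}\,dY .$$

**Theorem B (drift).** In Theorem A, suppose also that $u(x,0)=U(x,b_\pm|x|^{-a})+o(|x|^{-a})$ as $x\to\pm\infty$, with $|b_\pm|\le\varepsilon_0$.

1. If $a>0$, then $t^{-(1-a)/2}\xi(t)\to-\kappa(b_+-b_-)\Phi_a(0)$.
2. If $a=0$, then $\xi(t)/\sqrt t$ converges to the unique root of $e^{\kappa b_+}\Phi_0(X)=e^{\kappa b_-}\Phi_0(-X)$. If $b_\pm=0$, then moreover $\|(u-U[\xi(t),0])(\cdot,t)\|_{L^\infty}\to0$.

So the bound on $\xi$ is sharp for every $a$. For $a<1$, arbitrarily small perturbations can send the defect to infinity.

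We call solutions of $w_t=dw_{xx}$ *caloric*. A smooth caloric function $W(X,T)$ on $\mathbb R\times[0,T_1]$ is *admissible* if:

- its zero set consists of uniformly Lipschitz curves $X_j(T)$, indexed by a nonempty finite or infinite interval of integers, with $\inf(X_{j+1}-X_j)>0$;
- $\log\big(|W|/\min_j|X-X_j|\big)$ extends to a Lipschitz function.

Polynomial and spatially periodic caloric functions with zeros are admissible as long as their real zeros stay simple. For $L\ge1$ put
$$w^*=LW\Big(\frac xL,\frac t{L^2}\Big),\qquad x_j^*(t)=LX_j\Big(\frac t{L^2}\Big),\qquad \psi_j^*=j\theta_*+\frac1\kappa\log\Big|\frac{w^*}{x-x_j^*}\Big| .$$
*Cell $j$* is the set of points whose nearest zero is $x_j^*(t)$.

**Theorem C (interaction).** For each admissible $W$ there are $\delta_0,C>0$ with the following property. Suppose that $|u-U[x_j^*,\psi_j^*]|\le\varepsilon$ on every cell $j$ at $t=0$, and that $\delta:=\varepsilon+L^{-1/28}\le\delta_0$. Then for $0\le t\le T_1L^2$ there are $\xi_j(t)$ with
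$$|\xi_j(t)-x_j^*(t)|\le C\delta\sqrt{1+t},\qquad |u-U[\xi_j(t),\psi_j^*]|\le C\delta\quad\text{on cell }j .$$

Two special cases address the questions behind [IS].

* **Attraction.** If $W(X,0)=\prod_j(X-X_j(0))$, the zeros obey the classical equations (see [Ca])
$$\dot x_j^*=-2d\sum_{i\ne j}\frac1{x_j^*-x_i^*}.$$
Two defects prepared in this way at $\pm L$ are later at $\pm\sqrt{L^2-2dt}+O(\delta L)$. This holds up to any fixed fraction of the collision time $L^2/2d$.
* **Neumann walls.** For the reversible defects of [IS], the Neumann problem on $[-L,L]$ extends to the line by reflection. Take $W=e^{-d\pi^2T/4}\sin(\pi X/2)-\beta$ with $0<|\beta|<1$. The off-centre defect then moves towards the nearer wall, following $\sin(\pi x_0^*/2L)=\beta e^{d\pi^2t/4L^2}$.

**Scope.** As in the theorems for the other three types of defects, spectral stability is a hypothesis. Section 7 verifies all hypotheses for an explicit system (1.1) with gradient terms. We do not verify them for a particular system with $F=f(u)$. Theorem C does not describe the collision itself, and we have not optimized the exponent $1/28$.

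### 1.4 Method

Formally, the far-field phase obeys $\phi_t=d\phi_{xx}+\nu\phi_x^2$ [DSSS]. So $e^{\kappa\phi}$ is caloric, and the defect corresponds to the function $|x|$. Our main observation is that one should give this function opposite signs on the two sides of the core. If $u\approx U[\xi,\psi]$, then
$$w=(x-\xi(t))\,e^{\kappa\psi(x,t)}$$
is approximately caloric *across* the core. Theorem 8 proves this locally, with an error that gains a power of the scale. The three theorems then follow from estimates for the heat equation.

The linear theory uses compactness and Liouville theorems, in the spirit of Avellaneda and Lin [AL]. It shows that the period map is a Ritt operator modulo the translation mode. The space-time change of variables in Section 4 follows [BNSZ2]. The use of the Cole–Hopf transform for bounded perturbations follows [dR].

## 2. Preliminaries

We use two standard facts about linear systems $v_t=Dv_{xx}+a_1v_x+a_0v+h$ with bounded coefficients. Differences of solutions of (1.1) satisfy such systems.

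* **(P1)** On time intervals of bounded length, a bounded solution is controlled by its initial value and by $h$. This holds in the supremum norm, with or without the weight $e^{-|x-x'|}$.
* **(P2)** Interior parabolic estimates hold, up to the final time. In particular, all derivatives of bounded solutions of (1.1) are bounded away from the parabolic boundary.

We write $(y,s)$ for the arguments of $U$, and set
$$V=U_y-kU_s,\qquad U_1=u_1(\vartheta),\qquad P=p(\vartheta).$$
Then $\partial_\xi U[\xi,\psi]=-V[\xi,\psi]$ and $\mathcal K=\operatorname{span}\{U_s,V\}$. Hypotheses (H1) and (H2) give
$$V=qU_s+q'U_1+O(\langle y\rangle^{-3}),\qquad|V|\le C\langle y\rangle^{-1}, \tag{2.1}$$
$$\mathcal L^*P=O(\langle y\rangle^{-1}),\qquad\mathcal LU_1=2DU_{sy}+F_2U_s+O(\langle y\rangle^{-1}). \tag{2.2}$$
Let $H_{y_0}=(y-y_0)U_s+U_1$. Put $V_{y_0}=(V-q(y_0)U_s)/q'(y_0)$ for large $|y_0|$, and $V_{y_0}=V$ otherwise. Then $V_{y_0}\in\mathcal K$, and
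$$V_{y_0}=H_{y_0}+O\big(\langle y-y_0\rangle^3/\langle y_0\rangle\big). \tag{2.3}$$
For $|y-y_0|\le|y_0|/2$ this is Taylor's formula for $q$. Otherwise it follows from $|V_{y_0}|\le C\langle y_0\rangle^2$.

**Lemma 1.** There is $\ell_0$ such that, for all $y_0,s$ and all scalars $\alpha,\beta$,
$$|\alpha|+|\beta|\le C\sup_{|y-y_0|\le\ell_0}|\alpha U_s+\beta H_{y_0}|,\qquad|\alpha|+|\beta|\le C\sup_{|y|\le\ell_0}|\alpha U_s+\beta V| .$$

*Proof.* There are $c,\ell_1>0$ such that, at each time, every interval of length $\ell_1$ contains a point where $|U_s|\ge c$. Indeed, if $k=0$ then $u_0'$ never vanishes. If $k\neq0$, then in the far field $\vartheta$ runs through a period on intervals of bounded length.

Choose such points $y_\pm$ within distance $\ell_1$ of the two ends of the window. Let $S$ be the first supremum. Then $|\alpha+\beta(y_\pm-y_0)|\le CS+C|\beta|$, with $C$ independent of $\ell_0$. For large $\ell_0$, subtraction bounds $\beta$ and then $\alpha$. The second inequality follows from the first and (2.3) at one large $y_0$, after enlarging $\ell_0$. ∎

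We record three ways to compare translates of the defect.

* **(R1)** There is $c_0>0$ such that, if $|\xi-\xi'|+|\tau-\tau'|\le c_0$, then at each time
$$|\xi-\xi'|+|\tau-\tau'|\le C\sup_{|x-\xi|\le\ell_0}|U[\xi,\tau]-U[\xi',\tau']|.$$
If $\xi=\xi'$, the window may be centred anywhere.
* **(R2)** Suppose $y=x-\xi$ is large in modulus, $|\xi-\xi'|\le|y|/2$, and $(x-\xi)e^{\kappa\tau}=(x-\xi')e^{\kappa\tau'}$. Then at $x$ we have $|U[\xi,\tau]-U[\xi',\tau']|\le C|\xi-\xi'|\,y^{-2}\log|y|$.
* **(R3)** As $y=x-\xi\to\pm\infty$, we have $U[\xi,\tau]=u_0(t+kx+\tau+\kappa^{-1}\log|y|+\theta_\pm)+O(|y|^{-1}\log|y|)$.

(R1) follows from Lemma 1 and Taylor's formula. For (R2), differentiate in $\xi$ along the curve on which $(x-\xi)e^{\kappa\tau}$ is constant. The derivative is $-V+U_s/(\kappa y)=O(y^{-2}\log|y|)$. (R3) follows from (1.2).

**Lemma 2 (residual).** Let $\xi(t),\psi(x,t)$ be smooth, with $|\psi_x|+|\psi_{xx}|\le1$. Put $y=x-\xi$ and $u^{\rm ap}=U[\xi,\psi]+\psi_xU_1[\xi,\psi]$. Then
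$$\mathcal F(u^{\rm ap})=(\psi_t-q\dot\xi)u_0'-\psi_{xx}g_d-(2q\psi_x+\psi_x^2)g_\nu+\psi_{xt}u_1-\psi_{xxx}Du_1+\mathrm{Err}.$$
Here $q=q(y)$, the profiles are evaluated at $t+kx+\psi+\theta(y)$, and
$$|\mathrm{Err}|\le C\big(\langle y\rangle^{-1}+|\psi_x|+|\psi_{xx}|\big)\Big(|\psi_t|+|\psi_{xx}|+\psi_x^2+\frac{|\dot\xi|+|\psi_x|}{\langle y\rangle}\Big).$$

*Proof.* For a parameter $b$, put $g=U+bU_1$ and $\mathcal D=\partial_y+b\partial_s$, and let $\mathcal R(b)=g_s-D\mathcal D^2g-F(g,\mathcal Dg)$. With $b=\psi_x$, the chain rule gives
$$\begin{aligned}\mathcal F(u^{\rm ap})={}&\mathcal R(b)+\psi_tg_s-\dot\xi(g_y-kg_s)-\psi_{xx}(Dg_s+2D\mathcal DU_1+F_2U_1)\\&+\psi_{xt}U_1-\psi_{xxx}DU_1+O(\psi_{xx}^2).\end{aligned}$$
By (H2), the difference $\mathcal R(b)-\mathcal N_{q+b}(u_0+(q+b)u_1)(\vartheta)$ and its $b$-derivative are $O(\langle y\rangle^{-2})$. Since $\mathcal R(0)=0$, integration in $b$ gives
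$$\mathcal R(b)=-(2qb+b^2)g_\nu+O\big(|b|(\langle y\rangle^{-2}+b^2)\big).$$
The other terms are expanded using (H2) and (2.1). ∎

Linearizing at $\psi=0$ gives, for $\psi=\psi(y)$,
$$\mathcal L(\psi U_s+\psi'U_1)=-\psi''g_d-2q\psi'g_\nu-\psi'''Du_1+O\Big(\frac{|\psi''|}{\langle y\rangle}+\frac{|\psi'|}{\langle y\rangle^2}\Big). \tag{2.4}$$

## 3. Linear theory

Functions in this section may be complex valued.

### 3.1 Approximation by the kernel

**Lemma 3.** Let $\mathcal L^\infty$ be the linearization about $u_0(t+kx)$. For small $\eta>0$, every periodic solution of $\mathcal L^\infty v=0$ with $|v|\le Ce^{\eta|x|}$ lies in the span of $u_0'$ and $xu_0'+u_1$. For $\lambda$ as in (H3.1), the equation $(\lambda+\mathcal L^\infty)v=0$ has no nonzero bounded periodic solution.

*Proof.* In the variables $(x,t+kx)$ we have $\mathcal L^\infty=A(\partial_x)$. On the $j$-th Fourier mode, the principal part of $A(\mu)$ is $2\pi ij-D(\mu+2\pi ijk)^2$. For $|\operatorname{Re}\mu|\le1$ and large $|\operatorname{Im}\mu|$, it has size $|j|+|\mu+2\pi ijk|^2$. This is large uniformly in $j$ and dominates the lower-order terms. So $(\lambda+A(\mu))^{-1}$ exists and is bounded there.

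By (H1) and the analytic Fredholm theorem, the inverse is holomorphic in a strip $|\operatorname{Re}\mu|\le2\eta$, except for a pole at $\mu=0$ when $\lambda=0$.

Let $\chi(x)$ be a smooth step function from $0$ to $1$. Then $g=(\lambda+\mathcal L^\infty)(\chi v)$ is smooth and has compact support in $x$. Invert the two-sided Laplace transforms of $\chi v$ and $(1-\chi)v$ on the lines $\operatorname{Re}\mu=\pm2\eta$, and add. This gives
$$v=\operatorname{Res}_{\mu=0}\,e^{\mu x}(\lambda+A(\mu))^{-1}\hat g(\mu).$$
Thus $v=0$ in the second case, and $v$ is a polynomial in $x$ in the first.

The solutions of degree at most one are those listed. A solution of higher degree could be differentiated to one of degree two. This would give $g_d+\alpha Bu_0'\in\operatorname{Ran}A_0$ for some $\alpha$, contradicting $d\ne0$. ∎

Fix $\eta$ as in Lemma 3 and (H3.2). Let $\|v\|_{y_0}=\sup e^{-\eta|y-y_0|}|v|$.

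**Lemma 4.** For all bounded smooth periodic $v$ and all $y_0$,
$$\min_{h\in\mathcal K}\|v-h\|_{y_0}\le C\|\mathcal Lv\|_{y_0}.$$

*Proof.* Otherwise there are $v_n,y_n$ with $\|v_n\|_{y_n}=\min_h\|v_n-h\|_{y_n}=1$ and $\|\mathcal Lv_n\|_{y_n}\to0$. By (P2), a subsequence of $v_n(y_n+\cdot)$ converges locally uniformly. The limit is annihilated by a translate of $\mathcal L$ if $y_n$ is bounded, and by a translate of $\mathcal L^\infty$ if $|y_n|\to\infty$.

By (H3.2), or by Lemma 3 and (2.3), there are $h_n\in\mathcal K$ with $|h_n|\le C\langle y-y_n\rangle^3$ such that $(v_n-h_n)(y_n+\cdot)\to0$ locally uniformly. Since $\|v_n-h_n\|_{y_n}\ge1$, there are points $y_n'$ with $|y_n'-y_n|\to\infty$ and
$$e^{-\eta|y_n'-y_n|}\sup_s|v_n(y_n',s)|\ge\tfrac12 .$$
A subsequence of $e^{-\eta|y_n'-y_n|}v_n(y_n'+\cdot)$ converges to a nonzero periodic solution for a translate of $\mathcal L$ or $\mathcal L^\infty$. It is bounded on the whole line by $e^{\eta y}$ or by $e^{-\eta y}$. By (H3.2), (2.1) and Lemma 3, no such solution decays exponentially at one end. This is a contradiction. ∎

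### 3.2 A decomposition

Fix a smooth weight $\varphi_0\ge0$, supported in $[-2\ell_0,2\ell_0]\times[-1,0]$ and positive on $[-\ell_0,\ell_0]\times\{-\frac12\}$. For a function $v(y,s)$, not necessarily periodic, we make two definitions.

* $-\xi(s_0)$ is the coefficient $\beta$ in the best approximation of $v$ by $\alpha U_s+\beta V$, in $L^2$ with weight $\varphi_0(y,s-s_0)$.
* $\Pi v(y_0,s_0)$ is the coefficient $\alpha$ in the best approximation of $v$ by $\alpha U_s+\beta H_{y_0}$, in $L^2$ with weight $\varphi_0(y-y_0,s-s_0)$.

By Lemma 1 the Gram matrices are uniformly invertible. Hence $\xi$, $\Pi v$ and each of their derivatives are bounded by $C\sup|v|$ over the respective window. Put $\psi=\Pi v+\xi\,\Pi V$, and define $z$ by
$$v=\psi U_s+\psi_yU_1-\xi V+z. \tag{3.1}$$
The triple $(\xi,\psi,z)$ depends linearly on $v$. Adding a constant multiple of $V$ to $v$ only shifts $\xi$ by a constant. Also $\Pi(\alpha U_s+\beta H_j)=\alpha+\beta(y-j)$. Below, $\partial^2\psi$ stands for all second derivatives in space and time.

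**Lemma 5.** Let $0<\gamma\le1$ and $G(y)=\gamma^2+\gamma\langle y\rangle^{-1}$. Let $v$ be smooth on $\mathbb R\times[s_0-2,s_0]$. Suppose that $|v-\beta V|\le1$ for some constant $\beta$, that $|\mathcal Lv|\le G$, and that $|v(y,s)-v(y,s-1)|\le G$ for $s_0-1\le s\le s_0$. Then at time $s_0$
$$|\psi|\le C,\qquad|\dot\xi|+|\psi_y|\le C\gamma,\qquad|z|+|\psi_s|+|\partial^2\psi|\le CG .$$

*Proof.* We may take $\beta=0$, and then $|\psi|\le C$.

Choose a smooth $\chi$ supported in $(s_0-2,s_0)$ with $\sum_n\chi(s+n)=1$. The periodic function $\bar v=\sum_n(\chi v)(y,s+n)$ satisfies $|\bar v-v|+|\mathcal L\bar v|\le CG$. Since $G(y)\le G(j)\langle y-j\rangle$, Lemma 4 gives for each $j\in\mathbb Z$ an element $h_j=\alpha_jU_s+\beta_jV$ with
$$|v-h_j|\le CG(j)e^{\eta|y-j|}.$$
Expand $h_{j+1}-h_j$ in the basis $U_s,V_j$. Lemma 1 and (2.3) give $|\beta_{j+1}-\beta_j|\le C\langle j\rangle^2G(j)$. Summing, $|\beta_j-\beta_0|\le C\langle j\rangle^3G(j)$. Therefore $h_j-\beta_0V=a_jU_s+b_jV_j$ with $|b_j|\le C\langle j\rangle G(j)$. By (2.3),
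$$v-\beta_0V=a_jU_s+b_jH_j+O(G(j))\qquad\text{for }|y-j|\le2\ell_0+1 .$$
The estimate for $v-h_0$ shows that $\xi+\beta_0$ and its derivatives are $O(\gamma)$. Hence, for $|y-j|\le1$, the function $\psi-a_j-b_j(y-j)$ and its derivatives are $O(G(j))$.

This proves the bounds on $\dot\xi$, $z$, $\psi_s$ and $\partial^2\psi$. It also gives $|\psi_y|\le C\langle y\rangle G\le C\gamma$ for $|y|\le1/\gamma$. For $|y|\ge1/\gamma$, interpolate between $|\psi|\le C$ and $|\psi_{yy}|\le C\gamma^2$. ∎

### 3.3 The resolvent and the evolution

**Proposition 6.** Fix $\lambda_1>0$. Let $\lambda\neq0$ satisfy $0\le\operatorname{Re}\lambda\le\lambda_1$ and $|\operatorname{Im}\lambda|\le\pi$, and put $\gamma=\min(1,|\lambda|^{1/2})$. Every bounded smooth periodic $v$ satisfies
$$\min_\beta\big(\|v-\beta V\|_\infty+\gamma|\beta|\big)\le C\gamma^{-2}\|(\lambda+\mathcal L)v\|_\infty .$$

*Proof.* Otherwise there is a sequence along which the left side equals $1$ and $(\lambda+\mathcal L)v=o(\gamma^2)$. We omit the index and pass to subsequences freely.

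Suppose $\lambda$ has a nonzero limit. Translate to points where $|v|$ is nearly maximal. The limit contradicts (H3.1) or Lemma 3.

So $\lambda\to0$. We may assume $\lambda/\gamma^2\to\hat\lambda$, where $|\hat\lambda|=1$ and $\operatorname{Re}\hat\lambda\ge0$. By (2.1) we have $|\mathcal Lv|\le CG$, so Lemma 5 applies. Freeze $\xi$ and $\psi$ at $s=0$. Then (3.1) still holds with $z=O(G)$, and $|\xi|\le C/\gamma$.

Consequently $\gamma\xi\to\Xi$, and $\psi(Y/\gamma)$ converges locally uniformly to a bounded Lipschitz function $\Psi(Y)$. Test the equation against $\gamma^{-1}\varphi(\gamma y)P$ over one period, where $\varphi\in C_c^\infty(\mathbb R\setminus\{0\})$. By (2.2), $\mathcal L^*(\varphi(\gamma y)P)=O(\gamma)$. Since $z=O(\gamma^2)$ on the support, $z$ contributes $O(\gamma)$. For the other terms use (2.4). The time average of $P\cdot Du_1$ is constant, so the term with $\psi'''$ contributes $O(\gamma)$ after one integration by parts. Since $\nu/\kappa=d$, the limit is
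$$\hat\lambda\Big(\Psi-\frac\Xi{\kappa Y}\Big)=d\Big(\Psi''+\frac2Y\Psi'\Big),\qquad Y\ne0 .$$
Thus $w=\kappa Y\Psi-\Xi$ solves $dw''=\hat\lambda w$ for $Y\neq0$. Since $\Psi$ is Lipschitz, $w$ is $C^1$ at $0$. So it solves the equation on all of $\mathbb R$. It grows at most linearly, hence $w=0$. Therefore $\Xi=0$ and $\Psi=0$.

Repeat the argument around any points $y_n$ with $\gamma|y_n|\to\infty$. The limit is a bounded solution of $d\Psi''=\hat\lambda\Psi$, hence zero. So $\|\psi\|_\infty\to0$, and $\|v+\xi V\|_\infty+\gamma|\xi|\to0$. This is a contradiction. ∎

We use the following theorem of Nagy–Zemánek [NZ] and Lyubich [Ly].

> Let $T$ be a bounded operator on a complex Banach space with spectrum in the closed unit disc. If $\|(\zeta-T)^{-1}\|\le C/|\zeta-1|$ for $|\zeta|>1$, then $\|T^n\|+n\|(T-1)T^n\|$ is bounded in $n$.

**Proposition 7.** Let $r\ge3$, and let $v$ be smooth and bounded on $\mathbb R\times[s_0-r^2,s_0]$. Suppose $|\mathcal Lv|\le\mu$, and $\min_\beta\|(v-\beta V)(\cdot,s)\|_\infty\le\varepsilon$ for each $s$. Put $E'=\varepsilon/r+r\mu$. Then at time $s_0$
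$$|\dot\xi|+|\psi_y|\le CE',\qquad|z|+|\psi_s|+|\partial^2\psi|\le CE'\Big(\frac1{\langle y\rangle}+\frac{\log r}r\Big).$$

*Proof.* Let $S(s,s')$ be the evolution operator of $\mathcal Lv=0$ on $C_b(\mathbb R)$. Put $M=S(1,0)$ and $V^0=V(\cdot,0)$, so that $MV^0=V^0$.

Suppose $(\zeta-M)g=h$, where $\zeta=e^\lambda$ and $\lambda$ is as in Proposition 6 with $\lambda_1$ large. Let $\chi$ be smooth, equal to $0$ near $s=0$ and to $1$ near $s=1$. Then
$$\tilde v(s)=e^{-\lambda s}S(s,0)(Mg+\chi(s)h),\qquad0\le s\le1,$$
extends to a smooth periodic function with $\|(\lambda+\mathcal L)\tilde v\|_\infty\le C\|h\|_\infty$. Moreover $\zeta g=\tilde v(0)+h$. So
$$\min_\beta\big(\|g-\beta V^0\|_\infty+\gamma|\beta|\big)\le C\gamma^{-2}\|h\|_\infty . \tag{3.2}$$
A spectral point of maximal modulus is an approximate eigenvalue. Hence the spectrum of $M$ lies in the closed unit disc. By (3.2), the quoted theorem applies to $M$ on the quotient $\mathcal X=C_b/\mathbb CV^0$. Thus
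$$\|M^ng\|_{\mathcal X}+n\|(M-1)M^ng\|_{\mathcal X}\le C\|g\|_\infty .$$
Now take $\zeta=1+1/n$ and write
$$(M-1)M^ng=\big[(\zeta-1)(\zeta-M)^{-1}-1\big](\zeta-M)M^ng .$$
The operator in brackets annihilates $V^0$, and by (3.2) it has norm $O(\sqrt n)$ on $C_b$. The vector it acts on has norm $O(\|g\|_\infty/n)$ in $\mathcal X$. So $\|(M-1)M^ng\|_\infty\le Cn^{-1/2}\|g\|_\infty$. Together with the bound in $\mathcal X$ and (2.1), this yields
$$|(M-1)M^ng|(y)\le C\big(n^{-1}+n^{-1/2}\langle y\rangle^{-1}\big)\|g\|_\infty .$$
By (P1), Lemma 5 therefore applies to $S(s,n)g/(C\|g\|_\infty)$ with $\gamma=(s_0-n)^{-1/2}$, for every integer $n\le s_0-4$.

Let $n_0=\lceil s_0-r^2\rceil$. Duhamel's formula gives, on $[s_0-1,s_0]$,
$$v=\beta V+\sum_{n_0\le n\le s_0-4}S(s,n)g_n+O(\mu),$$
with $\|g_{n_0}\|_\infty\le\varepsilon$ and $\|g_n\|_\infty\le C\mu$ for $n>n_0$. Summing the estimates of Lemma 5 proves the proposition. ∎

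## 4. The local regularity theorem

An *$E$-modulation* of $u$ on a rectangle is a pair of $E$-Lipschitz functions $\xi(t),\psi(x,t)$ with $|u-U[\xi,\psi]|\le E$ there. Let
$$Q_R=\{|x-x_0|\le R,\ t_0-R^2\le t\le t_0\},\qquad\sigma=1/14.$$

**Theorem 8.** There are $\varepsilon_1,R_1,C>0$ with the following property. Let $0<\varepsilon\le\varepsilon_1$ and $R\ge R_1$. Let $u$ solve (1.1) on $Q_R$ and have an $\varepsilon$-modulation $(\xi^0,0)$ there. Assume one of the following:

* (I) $x_0=0$ and $|\xi^0|\le\varepsilon R$;
* (II) $|x_0|\ge2R$ and $\xi^0=0$.

Then $u$ has a $(C\varepsilon/R)$-modulation $(\xi,\psi)$ on $Q_{R/4}$ with $|\xi-\xi^0|+|\psi|\le C\varepsilon$, and with $\xi=0$ in case (II). Moreover, there is a caloric function $W$ on $Q_{R/4}$ with
$$|(x-\xi)e^{\kappa\psi}-W|\le C\varepsilon R^{-\sigma}(R+|x_0|).$$

*Proof.* **Step 1: improving a modulation.** Let $Q=[x_-,x_+]\times[t_-,t_0]$ satisfy $Q_{3R/4}\subset Q\subset Q_R$. Let $(\xi,\psi)$ be an $E$-modulation on $Q$. Suppose $E\le\bar\varepsilon$ and $|\psi|+|\xi-\xi^0|\le\bar\varepsilon$, with $\xi=0$ in case (II). Put
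$$r=K\bar\varepsilon/E,\qquad\ell=Kr,$$
and assume $\ell\le R/100$.

We claim that, for $K$ large and then $\bar\varepsilon$ small, there is an $E/2$-modulation $(\xi^+,\psi^+)$ on $[x_-+4\ell,x_+-4\ell]\times[t_-+2r^2,t_0]$ with
$$|\xi^+-\xi|+|\psi^+-\psi|\le C_0E. \tag{4.1}$$
All constants in this step are independent of $K$ and $\bar\varepsilon$.

*Change of variables.* Extend $\xi,\psi$ to the plane by nearest-point projection onto $Q$, and mollify them at unit scale. This changes them by $O(E)$ and makes all their derivatives $O(E)$. By (P2), $z=u-U[\xi,\psi]$ is $O(E)$ in $C^2$ at distance at least $1$ from the parabolic boundary.

Use the coordinates $(y,s)=(x-\xi,\,t+k\xi+\psi)$. Their Jacobian matrix is $I+O(E)$, and
$$\partial_t=(1+\psi_t)\partial_s-\dot\xi(\partial_y-k\partial_s),\qquad\partial_x=\partial_y+\psi_x\partial_s .$$
Substituting $u=U+z$ in (1.1) gives
$$\mathcal Lz+\psi_tU_s-\dot\xi V-\psi_x(2DU_{sy}+F_2U_s)-\psi_{xx}DU_s=O(E^2).$$
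For any scalar function $\chi$,
$$\mathcal L(\chi g)=\chi\mathcal Lg+\chi_sg-\chi_y(2Dg_y+F_2g)-\chi_{yy}Dg. \tag{4.2}$$
Since $\mathcal LU_s=\mathcal LV=0$, the function $v=z+\psi U_s-\xi V$ therefore satisfies $\mathcal Lv=O(E^2)$.

*Cutoff.* Let $\bar s(t)=t+k\xi(t)$, and define $\bar\xi$ by $\bar\xi(\bar s(t))=\xi(t)$. Then
$$g:=v+\bar\xi(s)V=\psi U_s+O(E)\quad\text{in }C^1.$$
Let $\chi(x)$ be a cutoff at scale $\ell$, supported in $[x_-+\ell,x_+-\ell]$ and equal to $1$ on $[x_-+2\ell,x_+-2\ell]$. Regard it as a function of $(y,s)$, and set
$$\hat v=\chi g+\chi_y\psi U_1-\bar\xi V,\qquad y\in\mathbb R,\quad\bar s(t_-+2)\le s\le\bar s(t_0-1).$$
By (4.2),
$$\mathcal L\hat v=\chi\mathcal Lv-(1-\chi)\bar\xi'V-\chi_y\psi\,(2DU_{sy}+F_2U_s-\mathcal LU_1)+O(E/\ell+\bar\varepsilon/\ell^2).$$
The second and third terms vanish unless $|y|\ge R/4$. So (2.1) and (2.2) give
$$|\mathcal L\hat v|\le C(E^2+E/\ell+\bar\varepsilon/\ell^2).$$
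Also $|\hat v+\bar\xi V|\le C\bar\varepsilon$. Hence Proposition 7 applies to the decomposition $(\hat\xi,\hat\psi,\hat z)$ of $\hat v$, up to a constant factor, with
$$E'=\frac{\bar\varepsilon}r+r\Big(E^2+\frac E\ell+\frac{\bar\varepsilon}{\ell^2}\Big)\le\Big(\frac3K+K\bar\varepsilon\Big)E .$$

*The new modulation.* We have $\hat v=\chi\psi U_s-\bar\xi V+O(E)$, and both coefficients are $CE$-Lipschitz. The definition of the decomposition then gives $\hat\xi=\bar\xi+O(E)$ and $\hat\psi=\chi\psi+O(E)$. In case (II), $\hat v$ vanishes near $y=0$, so $\hat\xi=0$.

For $t_-+2r^2\le t\le t_0-2$, put $\xi^+(t)=\hat\xi(\bar s(t))$ and $\psi^+(x,t)=\hat\psi(y,s)$. Where $\chi=1$, (4.1) holds and
$$u=U+(\hat\psi-\psi)U_s-(\hat\xi(s)-\xi)V+\hat\psi_yU_1+\hat z .$$
Let $E''=E'(\langle y\rangle^{-1}+r^{-1}\log r)$. Note that $E^2\le E''$ and $\hat\xi(s)-\xi^+(t)=O(E')$. Taylor's formula and the chain rule give
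$$\begin{gathered}u=U[\xi^+,\psi^+]+\psi^+_xU_1[\xi^+,\psi^+]+O(E''),\\|\dot\xi^+|+|\psi^+_x|\le CE',\qquad|\psi^+_t|+|\partial^2\psi^+|\le CE''.\end{gathered} \tag{4.3}$$

For $t\ge t_0-2$, keep $\xi^+$ and $\psi^+$ constant in time. There $z^+=u-U[\xi^+,\psi^+]$ solves a linear parabolic system whose source and initial value are $O(E')$. Moreover $|z^+|+|z_x^+|\le CE$. Multiply by one more cutoff at scale $\ell$ and apply (P1). This gives $|z^+|\le C(E'+E/\ell)\le CE'$ on the smaller interval.

We have obtained a $CE'$-modulation. Choosing $K$ and $\bar\varepsilon$ so that $CE'\le E/2$ proves the claim.

**Step 2: iteration.** Take $\bar\varepsilon=(1+2C_0)\varepsilon$. Apply Step 1 with $E=2^{-j}\varepsilon$ for $j=0,1,\dots$, as long as $\ell\le R/100$. The corrections (4.1) sum to at most $2C_0\varepsilon$. The scales $r$ and $\ell$ double at each step. So the rectangle loses at most $8R/100$ on each side and $R^2/100$ in time, and the assumptions of Step 1 persist.

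The last step has $r\asymp R$ and yields the asserted modulation $(\xi,\psi)$. From now on let $E=\varepsilon/R$. On $Q_{R/2}\cap\{t\le t_0-2\}$, this modulation satisfies (4.3) with
$$E'\le CE,\qquad E''\le CE(\langle y\rangle^{-1}+R^{-1}\log R).$$

**Step 3: the equation away from the core.** Set $R_*=R+|x_0|$, and choose new scales
$$\ell=R^{2/7},\qquad\rho=\ell^3=R^{6/7},\qquad h=R^{13/14}.$$
Replace $\xi,\psi$ by their mollifications at scale $\ell$ in $(x,t)$, using an even kernel. This changes $w=(x-\xi)e^{\kappa\psi}$ by $O(R_*E\ell)$, which is within the allowed error. In the region $|y|\ge\rho/2$, (4.3) implies two facts.

* Each of $\psi_t,\ \psi_{xx},\ q\dot\xi,\ q\psi_x,\ \psi_x^2$ is $O(E/\rho)$ and has first derivatives of size $O(E/(\rho\ell))$.
* With $u^{\rm ap}$ as in Lemma 2, the difference $z=u-u^{\rm ap}$ is $O(\ell^2E/\rho)=O(E/\ell)$.

By Lemma 2, $\mathcal F(u^{\rm ap})=O(E/\rho)$. So (P2) gives $z_x=O(E/\ell)$ as well.

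Let $\varphi$ be a test function supported in $|y|\ge\rho$, with $|\varphi|\le1$ and $|\varphi_t|+|\varphi_x|+|\varphi_{xx}|\le1/\rho$. Let $\vartheta=t+kx+\psi+\theta(y)$. Test the identity
$$0=\mathcal F(u^{\rm ap})+\mathcal F'(u^{\rm ap})z+O(|z|^2+|z_x|^2)$$
against $\varphi\,p(\vartheta)$. Since $A_0^*p=0$, the formal adjoint of $\mathcal F'(u^{\rm ap})$ maps this function to one of size $O(1/\rho)$. So the terms containing $z$ contribute $O(E/(\rho\ell))$ per unit area.

In $\mathcal F(u^{\rm ap})$, the last three terms of Lemma 2 obey the same bound. In the other terms we may replace $p\cdot u_0'$, $p\cdot g_d$ and $p\cdot g_\nu$ by their means $1$, $d$ and $\nu$, at the same cost. Indeed, a periodic function of mean zero is the derivative $\Gamma'$ of a periodic function. We have $\Gamma'(\vartheta)=\partial_t\Gamma(\vartheta)+O(E)$, and we integrate by parts in $t$.

Finally, by (1.2) we may replace $q$ by $1/(\kappa y)$. We obtain
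$$\Big|\iint\varphi\,\mathcal E\Big|\le\frac{CE}{\rho\ell}\,|\operatorname{supp}\varphi|,\qquad\mathcal E=\psi_t-\frac{\dot\xi}{\kappa y}-d\psi_{xx}-\frac{2d}y\psi_x-\nu\psi_x^2 . \tag{4.4}$$
Since $\nu=d\kappa$, direct differentiation gives $w_t-dw_{xx}=\kappa w\,\mathcal E$.

**Step 4: the core is removable.** We have
$$w_t=e^{\kappa\psi}(\kappa y\psi_t-\dot\xi),\qquad w_x=e^{\kappa\psi}(1+\kappa y\psi_x).$$
In case (I), $|y\psi_t|\le CE$ for $4\ell\le|y|\le2\rho$, and $|y\psi_t|\le CE\ell$ for $|y|\le4\ell$. So at each time
$$\int_{|y|\le2\rho}|w_t|\,dx+\operatorname*{osc}_{|y|\le2\rho}w_x\le CE\rho. \tag{4.5}$$

Let $\bar w$ be the convolution of $w$ with a smooth kernel of integral one at scale $h$. Take the kernel even in $x$ and supported in $[-h,h]\times[h,2h]$, so that only earlier times are used.

To estimate $\bar w_t-d\bar w_{xx}$, split the kernel by a cutoff in $y/\rho$ into parts supported in $|y|\ge\rho$ and $|y|\le2\rho$. The first part, multiplied by $h^2w/(CR_*)$, is an allowed test function in (4.4). For the second part use (4.5), after subtracting $w_x|_{y=0}$ from $w_x$ and integrating by parts once. On $Q_{R/4}$ this gives
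$$|\bar w_t-d\bar w_{xx}|\le CE\Big(\frac{R_*}{\rho\ell}+\frac\rho h\Big)\le C\varepsilon R_*R^{-2-\sigma}.$$
For the modulation of Step 2, the function $w-x$ is $CR_*E$-Lipschitz. So $\bar w$ differs from that $w$ by at most $CR_*Eh=C\varepsilon R_*R^{-\sigma}$.

Let $W$ be the caloric function on $Q_{R/4}$ with the parabolic boundary values of $\bar w$. The maximum principle completes the proof. ∎

## 5. Proof of Theorems A and C

We prove both theorems together.

* In case A there is one cell. We set $w^*=x$, $x_0^*=\psi_0^*=0$, $L=\infty$ and $\delta=\varepsilon$.
* In case C we set $a=0$ and consider only $t\le T_1L^2$.

Let $\mathsf d=\min_j|x-x_j^*(t)|$, and define
$$\omega=(1+|x|+\sqrt t)^{-a},\qquad\omega_0(t)=\omega(0,t),\qquad m=\frac{|w^*|}{\mathsf d}\,(1+\sqrt t+\mathsf d)\,\omega .$$
Then
$$e^{(t-t')d\partial_x^2}\,m(\cdot,t')\le C\,m(\cdot,t)\qquad(0\le t'\le t). \tag{5.1}$$
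In case A this holds because $m=(1+|x|+\sqrt t)^{1-a}$ and $1-a>-1$. In case C it follows from admissibility, which gives $m(x',t')\le Ce^{C|x-x'|/\sqrt{1+t}}\,m(x,t)$.

On cell $j$, enlarged by a small multiple of $L$, we have
$$|\dot x_j^*|+|\partial_x\psi_j^*|\le C/L,\qquad|\partial_t\psi_j^*|\le C/L^2. \tag{5.2}$$
By (R3) and the definition of $\theta_*$, the profiles $U[x_j^*,\psi_j^*]$ of neighbouring enlarged cells agree on their overlap up to $O(L^{-1}\log L)$.

Let $r(t)=\varsigma\sqrt{1+t}$, where $\varsigma>0$ is a small constant fixed in Step 2. The *inner region* of cell $j$ is $|x-x_j^*|\le r$, and the rest of the cell is its *outer region*. We prove the following statement by induction on $n$.

> $(\mathrm I_n)$ There are numbers $\xi_j^n$ such that, at time $t=n$,
> $$|\xi_j^n-x_j^*|\le\Lambda r\omega_0,\qquad|u-\tilde u^n|\le\Lambda\omega .$$
> Here $\tilde u^n=U[\xi_j^n,\psi_j^*]$ on the inner regions and $\tilde u^n=U[x_j^*,\psi_j^*]$ on the outer regions. For $n\ge1$, also $|\xi_j^n-\xi_j^{n-1}|\le c_0$.

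We will choose a large integer $t_1$, then $\Lambda$ as a large multiple of $\delta$, and finally $\delta$ small. Constants written $C$ are independent of $t_1$, $\Lambda$ and $n$.

**Step 1: bounded time intervals.** Assume $(\mathrm I_n)$ and fix $x'$. Let $\tilde U$ be the exact solution obtained by freezing the two parameters of $\tilde u^n$ at $(x',n)$. We claim that for $n\le t\le n+1$,
$$|\tilde u^n-\tilde U|\le C\Lambda\,\omega(x',n)\langle x-x'\rangle^3 .$$
By (2.1), exchanging the centres $\xi_j^n$ and $x_j^*$ costs $O(\Lambda\omega_0)$ where $|x-x_j^*|\ge r/100$, and $O(\Lambda r\omega_0)$ everywhere. The second bound is needed only when $|x-x'|\ge r/2$. An exchange is needed only when one of $x,x'$ is inner, and then $\omega_0\le C\omega(x',n)\langle x-x'\rangle^2$. In case C, the variation of the parameters and changes of cell cost $O(\langle x-x'\rangle L^{-1}\log L)$. This proves the claim.

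Now (P1) gives
$$|u-\tilde u^n|\le C\Lambda\omega\qquad(n\le t\le n+1). \tag{5.3}$$
The same argument, started from $t=0$, gives a constant $C_1=C_1(t_1)\ge1$ with
$$|u-U[x_j^*,\psi_j^*]|\le C_1\delta\omega\quad\text{on cell }j,\qquad0\le t\le2t_1 . \tag{5.4}$$
So $(\mathrm I_n)$ holds for $n\le2t_1$ with $\xi_j^n=x_j^*(n)$, provided $\Lambda\ge C_1\delta$.

Assume now $(\mathrm I_0),\dots,(\mathrm I_n)$ with $n\ge2t_1$. By (5.3) and (R1), $|\xi_j^{i+1}-\xi_j^i|\le C\Lambda\omega_0(i)$ for $t_1/4\le i<n$. Let $\xi_j^{\rm lin}(t)$ be the piecewise linear interpolation of these numbers, taken constant on $[n,n+1]$.

**Step 2: local caloric functions.** For each top time $t'\in[t_1,n+1]$, with $r=r(t')$, we use two kinds of cylinders:

* the *core cylinder* of radius $r$ centred at $x_j^*(t')$;
* *outer cylinders* of radius $r/40$, centred at points of cell $j$ at distance at least $r/20$ from $x_j^*(t')$.

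For such a cylinder $Q$, let $\tau_Q$ be the value of $\psi_j^*$ at the centre of its top. Translate space and time so that $U[x_j^*(t'),\tau_Q]$ becomes $U$. By (5.2) and (5.3), Theorem 8 applies. For core cylinders we use case (I) with $\xi^0=\xi_j^{\rm lin}-x_j^*(t')$, and for outer cylinders case (II). Its small parameter is
$$\varepsilon_Q=C\Lambda\omega+C'r/L,$$
where $C'$ is independent of $\varsigma$. Since $t\le T_1L^2$ in case C, we can fix $\varsigma$ so that the second term is as small as required. The weights $\omega$ and $m$ vary by bounded factors on $Q$.

Translating back, we obtain a $(C\varepsilon_Q/r)$-modulation $(\xi_Q,\psi_Q)$ on the cylinder of one quarter the radius. Put
$$w_Q=\pm(x-\xi_Q)\,e^{\kappa(\psi_Q-j\theta_*)},$$
where the sign is that of $w^*/(x-x_j^*)$. There is a caloric function $W_Q$ with
$$|w_Q-W_Q|\le C\,\mathsf e\,m,\qquad \mathsf e(t):=(\Lambda+r/L)\,r^{-\sigma}. \tag{5.5}$$

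**Step 3: gluing.** We claim that $|w_Q-w_{Q'}|\le C\mathsf em$ where the cylinders of one fifth the radius overlap. There both modulations approximate $u$ to within $C\varepsilon_Q/r$.

If both are core cylinders, their parameters differ by $O(\varepsilon_Q)$. Apply (R1) first at the core and then at a general point. This gives $|\xi_Q-\xi_{Q'}|+|\psi_Q-\psi_{Q'}|\le C\varepsilon_Q/r$, which suffices.

Otherwise the overlap is at distance at least $r/100$ from the centres. Rewrite the second modulation with the centre $\xi_Q$, adjusting its phase so that $w_{Q'}$ is unchanged. There are three possibilities.

* For two outer cylinders in case A, the centres already agree.
* For other pairs within one cell, the centres differ by $O(\varepsilon_Qr)$. By (R2) the rewriting costs $O(\varepsilon_Qr^{-1}\log r)$.
* Between neighbouring cells it costs $O(L^{-1}\log L)$, by (R3).

Each cost is $O(\mathsf e\omega)$. The two phases now differ by $O(\varepsilon_Q)$ and are $(C\varepsilon_Q/r)$-Lipschitz in $x$. So (R1) gives $|\log(w_Q/w_{Q'})|\le C\mathsf e\omega$. This proves the claim.

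The same comparison, made with (5.4), gives $|w_Q-w^*|\le C(C_1\delta+\mathsf e)m$ at $t=t_1$.

Choose a family of these cylinders with bounded overlap, and a partition of unity $\chi_Q$ on $\mathbb R\times[t_1,n+1]$. We take $\chi_Q$ supported in the cylinder of one eighth the radius, with $|\partial_x^i\partial_t^l\chi_Q|\le Cr^{-i-2l}$. Let $\bar w=\sum\chi_QW_Q$.

The differences $W_Q-W_{Q'}$ are caloric and of size $O(\mathsf em)$. So their gradients are $O(\mathsf em/r)$ where the supports overlap. Therefore
$$|\bar w_t-d\bar w_{xx}|\le C\mathsf em/t,\qquad|\bar w-w_Q|\le C\mathsf em. \tag{5.6}$$
The second bound holds, on one fifth the radius, for every cylinder of Step 2.

Both $\mathsf e(t)$ and $\int_{t_1}^t\mathsf e(t')\,dt'/t'$ are at most $C(\Lambda t_1^{-\sigma/2}+L^{-\sigma})$. Duhamel's formula and (5.1) now give
$$|\bar w-w^*|\le C\delta'm,\qquad\delta':=C_1\delta+\Lambda t_1^{-\sigma/2}. \tag{5.7}$$
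The same bound follows for $w_Q-w^*$ and $W_Q-w^*$.

**Step 4: recovering position and phase.** Consider the cylinders with top $t=n+1$, at that time. On an outer cylinder we have $\xi_Q=x_j^*$ and $m\le C\omega|w^*|$. Hence $|\psi_Q-\psi_j^*|\le C\delta'\omega$.

On a core cylinder, normalize $w^*,w_Q,W_Q$ and $m$ by the constant factor $e^{\kappa(\tau_Q-j\theta_*)}$. Then $m\asymp r\omega_0$. Evaluating $w_Q-w^*$ at $x=\xi_Q$ gives
$$|\xi_Q-x_j^*|\le C\delta'r\omega_0.$$
Interior estimates for caloric functions give $|\partial_x(W_Q-w^*)|\le C\delta'\omega_0$ and $|w^*_{xx}|\le C/r$ for $|x-x_j^*|\le r/6$. With $y=x-\xi_Q$, it follows from (5.5) that
$$\frac{w_Q(x)}y=\frac{w^*(x)-w^*(\xi_Q)}y+O\Big(\omega_0\Big(\delta'+\frac{\mathsf er}{|y|}\Big)\Big).$$
The difference quotient of $w^*$ differs from $w^*(x)/(x-x_j^*)$ by at most $|\xi_Q-x_j^*|\sup|w^*_{xx}|\le C\delta'\omega_0$. Hence
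$$|\psi_Q-\psi_j^*|\le C\omega_0(\delta'+\mathsf er/|y|).$$
Use this for $|y|\ge r^{1-\sigma/2}$. For smaller $|y|$, use that $\psi_Q-\psi_j^*$ is $(C\varepsilon_Q/r)$-Lipschitz. We get
$$|\psi_Q-\psi_j^*|\le C\omega_0\big(\delta'+(\Lambda+r/L)r^{-\sigma/2}\big)\qquad\text{for }|x-x_j^*|\le r/6 .$$

Set $\xi_j^{n+1}=\xi_Q(n+1)$. It lies within $C\varepsilon_Q\le c_0$ of $\xi_j^n$. On the rest of the inner region, use the outer cylinders and exchange centres by (2.1). Since $L^{-\sigma/2}\le\delta$, we have proved $(\mathrm I_{n+1})$ with $\Lambda$ replaced by
$$C_2\big(C_1\delta+\Lambda t_1^{-\sigma/4}\big),$$
where $C_2\ge1$ is independent of $t_1$. Choose $t_1$ so that $C_2t_1^{-\sigma/4}\le\frac12$, put $\Lambda=2C_2C_1\delta$, and take $\delta$ small. This closes the induction.

**Step 5: conclusion.** Theorem C follows from $(\mathrm I_n)$ and (5.3), after exchanging centres on the outer regions by (2.1).

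For Theorem A, put $\xi=\tau=0$ for $t\le2t_1$. For later times let $Q$ be the core cylinder with top $t$, and put $\xi(t)=\xi_Q(t)$ and $\tau(t)=\psi_Q(\xi(t),t)$. Then $|\xi-\xi_0^{\rm lin}|+|\tau|\le C\varepsilon\omega_0$, and (1.3) follows in the same way. Estimate (1.4) follows from the $(C\varepsilon\omega_0/r)$-modulation when $|x|\le r/4$, and from (1.3) otherwise. ∎

## 6. Proof of Theorem B

All the statements $(\mathrm I_n)$ now hold. So we may construct $\bar w$ on $\mathbb R\times[t_1,\infty)$, and it satisfies (5.6) with $\mathsf e\le C\varepsilon t^{-\sigma/2}$.

Fix $t_2\ge2t_1$. Apply (P1) to $u-U[0,b_\pm|x'|^{-a}]$, with the weight centred at $x'$. This shows that $u=U[0,b_\pm|x|^{-a}]+o(|x|^{-a})$ still holds at time $t_2$. By (R1) on the outer cylinders,
$$\bar w(x,t_2)-x=\big(\beta_\pm+O(\varepsilon t_2^{-\sigma/2})+o(1)\big)\,x|x|^{-a}\qquad(x\to\pm\infty).$$
Here $\beta_\pm=\kappa b_\pm$ if $a>0$, and $\beta_\pm=e^{\kappa b_\pm}-1$ if $a=0$. By (5.1) and (5.6),
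$$\bar w(\cdot,t)-x=e^{(t-t_2)d\partial_x^2}(\bar w(\cdot,t_2)-x)+O(\varepsilon t_2^{-\sigma/2}m). \tag{6.1}$$
Put $x=\sqrt t\,X$. Let $t\to\infty$, using dominated convergence and $1-a>-1$. Then let $t_2\to\infty$. We obtain, locally uniformly in $X$,
$$t^{-(1-a)/2}\big(\bar w(\sqrt tX,t)-\sqrt tX\big)\longrightarrow\beta_+\Phi_a(X)-\beta_-\Phi_a(-X).$$
By (5.6), $\bar w(\xi(t),t)=o(t^{(1-a)/2})$. If $a>0$, then $\xi/\sqrt t\to0$, and part 1 follows.

Let $a=0$. Since $X=\Phi_0(X)-\Phi_0(-X)$, every limit point of $\xi/\sqrt t$ solves the equation in part 2. That equation has exactly one root, because $\Phi_0$ increases strictly from $0$ to $\infty$.

If $b_\pm=0$, then (6.1) also gives $\sup_x|\bar w-x|/m\to0$. Step 4 of Section 5, with $\delta'=o(1)$, yields the uniform convergence. ∎

## 7. An example

The following system couples a bistable amplitude to an oscillating phase:
$$\alpha_t=\alpha_{xx}+2\alpha_x\phi_x+\alpha(1-\alpha^2),\qquad\beta_t=\beta_{xx}-\beta,\qquad\phi_t=\phi_{xx}+\phi_x^2+\alpha^2 .$$
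It is invariant under $(\alpha,\beta,\phi)\mapsto(-\alpha,-\beta,\phi+\frac12)$. The quotient is an open solid torus, which we embed in $\mathbb R^3$. After a cutoff away from the solutions below, the system has the form (1.1) with $D=I$.

The oscillation $(1,0,t)$ has period $1$ and $k=0$. Its linearization is triangular, with diagonal entries $\partial_x^2-2$, $\partial_x^2-1$ and $\partial_x^2$. So (H1) holds, with $u_1=0$ and $d=\nu=1$.

In the variables $g=e^{\phi-t}$ and $w=\alpha g$, the equations for $\alpha$ and $\phi$ become
$$w_t=w_{xx},\qquad g_t=g_{xx}-g+w^2/g .$$
Take $w=x$ and $\beta=0$. The positive $C^2$ function $|x|+c^{-1}e^{-c|x|}$ is a subsolution of $g''-g+x^2/g=0$ for $c=\sqrt2$, and a supersolution for $c=1$. These two functions are ordered, so there is a positive solution $g=|x|+O(e^{-|x|})$.

Then $(x/g,\,0,\,t+\log g)$ satisfies (H2), with $q=1/x$ for large $|x|$ and an exponentially small remainder. Its phase jumps by half a period, like the period-doubling defects that motivated [IS].

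To check (H3), expand a solution of the linearized problem in temporal Fourier modes. A mode with exponent $\mu\in\lambda+2\pi i\mathbb Z$ satisfies
$$\hat w''=\mu\hat w,\qquad\hat g''=(\mu+1+\alpha^2)\hat g-2\alpha\hat w,\qquad\hat\beta''=(\mu+1)\hat\beta .$$
Under the growth conditions of (H3) with $\eta=\frac12$, we get $\hat\beta=0$. We also get $\hat w=0$ unless $\mu=0$, in which case $\hat w$ is affine. If $\hat w=0$, then $|\hat g|''\ge|\hat g|$ in the sense of distributions, and the growth condition forces $\hat g=0$. This proves both parts of (H3).
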